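# Every 3-cohomology class of a locally compact group is the obstruction of a kernel on the hyperfinite II₁ factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a second countable locally compact group. We prove that every class in the Borel cohomology group $H^3(G,\mathbb T)$ is the Sutherland obstruction of a $G$-kernel on the hyperfinite II₁ factor. This was known for discrete groups (Jones) and compact groups (Wassermann). We also solve the problem with an arbitrary prescribed centre, and we realize every scalar class by a closed embedding $G\to\operatorname{Out}(L\mathbb F_\infty)$. The main tool is that circle-valued cocycles of every positive degree become coboundaries on a measure-preserving extension.

## 1. Introduction

Throughout, $G$ is a second countable locally compact group, von Neumann algebras have separable predual, and $R$ is the hyperfinite II₁ factor.

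A *$G$-kernel* on $M$ is an injective homomorphism $\kappa:G\to\operatorname{Out}(M)$ that has a Borel lift $\alpha:G\to\operatorname{Aut}(M)$. There are then a Borel map $u:G^2\to\mathcal U(M)$ and a Borel 3-cocycle $\omega$, with values in the unitary group of the centre, such that

$$\alpha_g\alpha_h=\operatorname{Ad}u(g,h)\circ\alpha_{gh},\tag{1}$$

$$\alpha_g(u(h,k))\,u(g,hk)=\omega(g,h,k)\,u(g,h)\,u(gh,k).\tag{2}$$

The class $\operatorname{Ob}(\kappa)=[\omega]$ is Sutherland's obstruction [Su]. It vanishes if $\kappa$ lifts to an action, and the converse holds when $M$ is properly infinite.

The *realization problem* asks which classes occur. In the analogous theory of abstract group extensions all classes do, by Eilenberg and Mac Lane [EM]. For kernels of locally compact groups on factors, the problem is Question (1) in the introduction of [Ni]; see also the introduction of [Ma].

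### Previous results

All classes in $H^3(G,\mathbb T)$ were known to occur in the following cases.

| Group | Factor | Source |
|---|---|---|
| finite cyclic | $R$ | Connes [Co] |
| countable discrete | $R$ | Jones [Jo] |
| compact | $R$ | Wassermann [Wa] |
| tori; compact simply connected semisimple Lie groups | hyperfinite III₁, via conformal nets | Bischoff–Karmakar [BK1, BK2] |
| compact connected abelian | $R$, and some full II₁ factor | Marrakchi [Ma] |
| compact | some full II₁ factor | Nishihara [Ni] |

Pickrell [Pi] gave a related construction, with Cartan subalgebras, for compact semisimple groups. I know of no previous general result for groups that are neither discrete nor compact.

### New results

A *$G$-space* is a standard probability space $(X,\mu)$ with a Borel action of $G$ that leaves $\mu$ quasi-invariant. Put $\sigma_gf=f\circ g^{-1}$, and let $\mathcal U(X)$ be the unitary group of $L^\infty(X)$, a Polish $G$-module. Every continuous action of $G$ on an abelian von Neumann algebra comes from a $G$-space [Mac].

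**Theorem A.** *Let $S$ be a $G$-space and $\omega:G^3\to\mathcal U(S)$ a Borel 3-cocycle. Then $M=L^\infty(S)\bar\otimes R$ carries a $G$-kernel that induces the given action on the centre and has obstruction $[\omega]$. One can choose $\alpha$ and $u$ so that (1) and (2) hold for all $g,h,k$, and so that:*

1. *Some Cartan subalgebra is invariant under every $\alpha_g$ and contains every $u(g,h)$.*
2. *For every Borel probability measure $m$ on $G$, the map $\pi_m:M\to L^\infty(G,m)\bar\otimes M$ given by $\pi_m(a)(g)=\alpha_g(a)$ satisfies*
$$\pi_m(M)'\cap\big(B(L^2(G,m))\bar\otimes M\big)=L^\infty(G,m)\bar\otimes L^\infty(S).$$

Property 2 is the analogue for kernels of strict outerness. Taking $S$ to be a point solves the realization problem.

**Corollary.** *Every class in $H^3(G,\mathbb T)$ is the obstruction of a $G$-kernel on $R$. The same holds on every factor $N\cong R\bar\otimes N$, and in particular on every injective factor not of type I.*

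For the second sentence, use $\alpha_g\otimes\mathrm{id}_N$. A unitary implementing this automorphism commutes with $1\otimes N$, so it lies in $R\otimes1$. Hence the kernel remains injective.

**Theorem B.** *Every class in $H^3(G,\mathbb T)$ is the obstruction of a kernel $G\to\operatorname{Out}(L\mathbb F_\infty)$ that is a homeomorphism onto a closed subgroup.*

Both theorems rest on a result in ergodic theory. By an *extension* of a $G$-space $X$ we mean a $G$-space $(X\times\Omega,\mu\otimes\nu)$ whose action has the form
$$g(x,y)=(gx,g_xy),$$
where every $g_x$ preserves the probability measure $\nu$. We regard $\mathcal U(X)$ as a submodule of $\mathcal U(X\times\Omega)$.

**Theorem C.** *Let $X$ be a $G$-space and $n\ge1$. Every Borel $n$-cocycle $G^n\to\mathcal U(X)$ becomes a coboundary on some extension of $X$.*

No amenability, unimodularity or continuity of cocycles is assumed.

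### The method and its sources

Our interest in the problem comes from a similar obstruction in Namitha and Sundar's analysis of decomposable product systems [NS]. They twist the multiplication of a Fock product system by Weyl unitaries $W(\Gamma(a,b))$, and the failure of associativity is a scalar 3-cocycle. Their admissibility equation is (2) with $u$ scalar. They also lower the degree by enlarging the coefficient module. This turns $\Gamma$ into a 1-cocycle, so that the 3-cocycle is governed by data of degree one.

Our construction resembles this scheme run backwards. Starting from an arbitrary 3-cocycle, we enlarge the coefficients twice to reach data of degree one. We then use those data to twist a crossed product or a Fock space.

The enlarged modules in the examples of [NS], like Moore's induced modules [Mo] for noncompact $G$, live on spaces of infinite measure. Our constructions need invariant probability measures, which Theorem C supplies. To prove it, we sample the cocycle on a Poisson process and choose a primitive uniformly at random.

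The twisted shift in Section 5 is Wassermann's device, as presented in [Ni, §2.1]. For compact groups he obtains its input from explicit formulas on $G$ and $G\times G$ with Haar measure. We obtain the input from Theorem C, and this requires additional random variables on the edges of $\mathbb Z$. Section 6 uses Shlyakhtenko's operator-valued semicircular systems [Sh].

## 2. Conventions

Cochains are Borel maps $G^n\to\mathcal U(X)$, with the usual coboundary $\delta$. For example,
$$\delta v(g,h)=v_g\,\sigma_g(v_h)\,\overline{v_{gh}},\qquad 
\delta u(g,h,k)=\frac{\sigma_g(u(h,k))\,u(g,hk)}{u(g,h)\,u(gh,k)}.$$
Identities between cochains hold in $\mathcal U(X)$ for all values of the group variables. Cochains defined almost everywhere give the same cohomology [Mo].

We use two standard measurability facts.

**(F1)** A Borel map $c:G^n\to\mathcal U(X)$ has a jointly Borel representative $G^n\times X\to\mathbb T$ that represents $c(\bar g)$ for every $\bar g$. To obtain one, take conditional expectations along a generating sequence of finite partitions and apply martingale convergence. Conversely, a jointly Borel function defines a cochain.

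**(F2)** A map $g\mapsto\alpha_g\in\operatorname{Aut}(M)$ is Borel if $g\mapsto\alpha_g(a_i)$ is Borel for a countable generating family $(a_i)$ in the unit ball. Indeed, $\alpha\mapsto(\alpha(a_i))_i$ is a continuous injection between Polish spaces, where the ball has the strong* topology. By the Lusin–Souslin theorem [Ke, 15.1], it is a Borel isomorphism onto its image.

## 3. Proof of Theorem C

### 3.1. Cochains on a set

For a set $I$, let $C^n(I)$ be the group of all functions $I^{n+1}\to\mathbb T$, with coboundary
$$(df)(i_0,\dots,i_{n+1})=\prod_{k=0}^{n+1}f(i_0,\dots,\widehat{i_k},\dots,i_{n+1})^{(-1)^k}.$$
Pullback along a map of sets commutes with $d$. For $r:I\to I$ and $f\in C^n(I)$ with $n\ge1$, put
$$(P_rf)(i_0,\dots,i_{n-1})=\prod_{k=0}^{n-1}f(ri_0,\dots,ri_k,i_k,\dots,i_{n-1})^{(-1)^k}.$$

If $df=1$, then for every $i_*\in I$,
$$f=d\big(f(i_*,\cdot)\big),\tag{3}$$
and
$$f=d(P_rf)\cdot r^*f.\tag{4}$$
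Identity (3) is the equation $df(i_*,i_0,\dots,i_n)=1$. Identity (4) follows from the usual prism identity $d(P_rf)\,P_r(df)=f/r^*f$; see [Ha, proof of Theorem 2.10].

### 3.2. A marked Poisson process

Consider the Poisson process on $G\times[0,\infty)$ whose intensity is left Haar measure times Lebesgue measure. Call the second coordinate of a point its *mark*. Almost every configuration $\Pi$ is locally finite and has the following two properties.

- **(P1)** Distinct points of $\Pi$ have distinct marks.
- **(P2)** The set $\Pi\cap(O\times[0,\infty))$ is infinite for every nonempty open $O\subset G$.

Let $\mathcal P$ be the standard Borel space of such configurations, with the Poisson law. This law is nonatomic. It is invariant under the action of $G$ induced by $g(p,t)=(gp,t)$.

By the Lusin–Novikov theorem [Ke, 18.10], we can enumerate configurations without repetition, in a Borel way:
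$$\Pi=\{(p_\Pi(k),t_\Pi(k)):k\in\mathbb N\},\qquad\mathbb N=\{0,1,\dots\}.$$
Translation by $g$ takes the $k$-th point of $\Pi$ to a point of $g\Pi$, whose index we call $\pi_{g,\Pi}(k)$. These permutations of $\mathbb N$ are Borel in $(g,\Pi)$ and satisfy
$$\pi_{gh,\Pi}=\pi_{g,h\Pi}\,\pi_{h,\Pi},\qquad p_{g\Pi}(\pi_{g,\Pi}k)=g\,p_\Pi(k).\tag{5}$$

Fix a relatively compact open neighbourhood $O$ of the identity $e$. For $h\in G$, let $j_\Pi(h)$ be the index of the point of least mark in $\Pi\cap(hO\times[0,\infty))$. This point exists by (P2) and local finiteness, and it is unique by (P1).

Put $r_\Pi=p_\Pi\circ j_\Pi:G\to G$. Both maps are jointly Borel, and
$$j_{g\Pi}(gh)=\pi_{g,\Pi}\,j_\Pi(h),\qquad r_{g\Pi}(gh)=g\,r_\Pi(h).\tag{6}$$

### 3.3. The extension

Let $c$ be the given $n$-cocycle, with a jointly Borel representative. For $x\in X$ define $c_x\in C^n(G)$ by
$$c_x(g_0,\dots,g_n)=c(g_0^{-1}g_1,\dots,g_{n-1}^{-1}g_n)(g_0^{-1}x).$$
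Then, with no exceptional set,
$$c_{gx}(gg_0,\dots,gg_n)=c_x(g_0,\dots,g_n).\tag{7}$$
The cocycle identity and quasi-invariance give
$$\text{for every }\bar g\in G^{n+2},\quad dc_x(\bar g)=1\ \text{ for almost every }x.\tag{8}$$

Define $\hat c(x,\Pi)\in C^n(\mathbb N)$ to be $p_\Pi^*c_x$ if this is a cocycle, and $1$ otherwise. The map $\hat c$ is Borel, and all its values are cocycles. Write $\pi\cdot f=(\pi^{-1})^*f$ for a permutation $\pi$ of $\mathbb N$. By (5) and (7),
$$\hat c(gx,g\Pi)=\pi_{g,\Pi}\cdot\hat c(x,\Pi).$$
Hence $G$ acts in a Borel way on
$$\widetilde X=\{(x,\Pi,\beta)\in X\times\mathcal P\times C^{n-1}(\mathbb N):d\beta=\hat c(x,\Pi)\}$$
by
$$g(x,\Pi,\beta)=(gx,g\Pi,\pi_{g,\Pi}\cdot\beta).$$

The group $K=\{z\in C^{n-1}(\mathbb N):dz=1\}$ is a closed subgroup of a countable power of $\mathbb T$, so it is compact and metrizable. By (3),
$$\beta_0(x,\Pi)=\hat c(x,\Pi)(0,\cdot)$$
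is a primitive of $\hat c(x,\Pi)$. Writing $\beta=\beta_0(x,\Pi)z$ therefore identifies $\widetilde X$ with $X\times\mathcal P\times K$. In these coordinates $g$ acts on the last variable by
$$z\longmapsto\frac{\pi_{g,\Pi}\cdot\beta_0(x,\Pi)}{\beta_0(gx,g\Pi)}\;(\pi_{g,\Pi}\cdot z).$$
This is a continuous automorphism of $K$ followed by a translation, so it preserves Haar measure.

Give $\Omega=\mathcal P\times K$ the product of the Poisson law and Haar probability measure. By Fubini's theorem, $\widetilde X=X\times\Omega$ is an extension of $X$.

### 3.4. The primitive

For $\tilde x=(x,\Pi,\beta)$ define
$$b_{\tilde x}=(P_{r_\Pi}c_x)\cdot j_\Pi^*\beta\in C^{n-1}(G).$$
This is jointly Borel. By (6) and (7), it is equivariant:
$$b_{g\tilde x}(gg_0,\dots,gg_{n-1})=b_{\tilde x}(g_0,\dots,g_{n-1}).$$

Fix $\bar g=(g_0,\dots,g_n)$. For each $\Pi$, the set
$$I_\Pi=\{g_0,\dots,g_n\}\cup p_\Pi(\mathbb N)$$
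is countable, and $r_\Pi$ maps it into itself. By (8), the restriction of $c_x$ to $I_\Pi$ is a cocycle for almost every $x$. By Fubini's theorem, this holds for almost every pair $(x,\Pi)$.

For such a pair $d\beta=p_\Pi^*c_x$, so $d(j_\Pi^*\beta)=r_\Pi^*c_x$. Applying (4) on $I_\Pi$ gives
$$db_{\tilde x}(\bar g)=d(P_{r_\Pi}c_x)(\bar g)\cdot(r_\Pi^*c_x)(\bar g)=c_x(\bar g).$$

Finally, put
$$b(h_1,\dots,h_{n-1})(\tilde x)=b_{\tilde x}(e,h_1,h_1h_2,\dots,h_1\cdots h_{n-1}).$$
By equivariance,
$$\delta b(h_1,\dots,h_n)(\tilde x)=db_{\tilde x}(e,h_1,\dots,h_1\cdots h_n).$$
Thus $\delta b=c$ in $\mathcal U(\widetilde X)$ for all $h_1,\dots,h_n$. ∎

We will also use the form of this extension. Its fibre is $\mathcal P\times K$, and $G$ acts on the coordinate in $\mathcal P$ by translation.

## 4. From degree three to degree one

Let $S$ and $\omega$ be as in Theorem A. Theorem C with $n=3$ gives an extension $X=S\times\Omega$ and a Borel map $u:G^2\to\mathcal U(X)$ with
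$$\delta u=\omega.\tag{9}$$

Let $G$ act on $X_2=S\times\Omega\times\Omega$ by
$$g(s,x,x')=(gs,g_sx,g_sx').$$
Let $u'$ and $u''$ be the pullbacks of $u$ along the projections to $(s,x)$ and $(s,x')$, respectively. Both have coboundary $\omega$, so $u'\overline{u''}$ is a 2-cocycle.

Theorem C with $n=2$ now gives an extension $Y=X_2\times\Omega'$ and a Borel map $v:G\to\mathcal U(Y)$ with
$$v_g\,\sigma_g(v_h)=u'(g,h)\,\overline{u''(g,h)}\,v_{gh}.\tag{10}$$

We think of $(s,x,x',y)\in Y$ as an edge from $(s,x)$ to $(s,x')$ with label $y$. Equation (10) says that the defect of $v$ on an edge is the ratio of the values of $u$ at its two ends.

## 5. Proof of Theorem A

**The algebra.** Let $Z=S\times(\Omega\times\Omega')^{\mathbb Z}$ with the product measure. Define
$$g\big(s,(x_k,y_k)_k\big)=\Big(gs,\big(g_sx_k,\;g_{(s,x_k,x_{k+1})}y_k\big)_k\Big).$$
This is a Borel action. For fixed $g$ and $s$, it preserves the law of $(x_k)$. Given also $(x_k)$, it preserves the law of $(y_k)$. So $Z$ is an extension of $S$.

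The action commutes with the shift
$$T\big(s,(x_k,y_k)_k\big)=\big(s,(x_{k+1},y_{k+1})_k\big).$$
Put $B=L^\infty(Z)$ and $M=B\rtimes\mathbb Z$, with canonical unitary $U$ satisfying $UfU^*=f\circ T$. The Bernoulli shift is essentially free, ergodic and measure preserving. Therefore
$$M=L^\infty(S)\bar\otimes\big(L^\infty((\Omega\times\Omega')^{\mathbb Z})\rtimes\mathbb Z\big)\cong L^\infty(S)\bar\otimes R,$$
and $B$ is a Cartan subalgebra.

**The automorphisms.** Regard $u(g,h)$ as a function of $(s,x_0)$, and $v_g$ as a function of $(s,x_0,x_1,y_0)$. Both coordinate maps are equivariant. So (9) holds in $B$, and (10) becomes
$$v_g\,\sigma_g(v_h)=u(g,h)\,\overline{u(g,h)\circ T}\;v_{gh}.\tag{11}$$

Since $\sigma_g$ commutes with the shift, it extends to an automorphism of $M$ fixing $U$. Every unitary $v\in B$ also defines an automorphism that fixes $B$ pointwise and sends $U$ to $vU$. Composing these, we get automorphisms $\alpha_g$ with
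$$\alpha_g(f)=\sigma_g(f)\quad(f\in B),\qquad\alpha_g(U)=v_gU.$$
The map $\alpha$ is Borel by (F2), and it induces the given action on $L^\infty(S)$.

Equation (1) holds on $B$ because $B$ is abelian. It holds on $U$ by (11):
$$\alpha_g\alpha_h(U)=\sigma_g(v_h)v_gU=u(g,h)\,v_{gh}U\,u(g,h)^*.$$
Equation (2) is exactly (9). Property 1 is clear.

**Property 2.** Let $\Pi_k(z)\in\mathcal P$ be the Poisson coordinate of $x_k$. Independent Poisson configurations almost surely have disjoint sets of marks. Let $Z_0\subset Z$ be the conull Borel set where this holds for all pairs of distinct indices.

The map
$$(g,z,k)\longmapsto(z,g^{-1}T^kz)\tag{12}$$
is injective on $G\times Z_0\times\mathbb Z$. Indeed, if $g^{-1}T^kz=h^{-1}T^lz$, then $g^{-1}\Pi_k(z)=h^{-1}\Pi_l(z)$. Translations do not change marks, so $k=l$. Then (P1) gives $g=h$.

Represent $M$ on $L^2(Z\times\mathbb Z)$ by
$$(f\xi)(z,k)=f(T^kz)\xi(z,k),\qquad(U\xi)(z,k)=\xi(z,k+1).$$
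Multiplication by any bounded function of $z$ alone commutes with $M$.

Let $Q$ belong to the relative commutant in property 2. For every bounded Borel function $f$ on $Z$, the operator $Q$ commutes with multiplication by $f(z)$. It also commutes with $\pi_m(f)$, which is multiplication by $f(g^{-1}T^kz)$. By the injectivity of (12) and the Lusin–Souslin theorem, these functions generate $L^\infty(G\times Z\times\mathbb Z)$.

Thus $Q$ commutes with $L^\infty(G,m)\otimes1$, so $Q\in L^\infty(G,m)\bar\otimes M$. Testing on a countable generating set shows that $Q(g)$ commutes with $\alpha_g(M)=M$ for almost every $g$. Hence $Q\in L^\infty(G,m)\bar\otimes L^\infty(S)$. The reverse inclusion is immediate.

**Injectivity.** By (1), $\alpha_e$ is inner. Suppose $\alpha_g$ is inner for some $g\ne e$. Then $\alpha_g=\operatorname{Ad}w\circ\alpha_e$ for a unitary $w\in M$. Let $m$ be the uniform measure on $\{e,g\}$. The $2\times2$ matrix with $w$ in position $(g,e)$ and zeros elsewhere commutes with $\pi_m(M)$. This contradicts property 2. ∎

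## 6. Proof of Theorem B

Apply Section 4 with $S$ a point. The actions on $X$ and on $Y=X\times X\times\Omega'$ then preserve the probability measures. Put $A=L^\infty(X)$.

### 6.1. A Fock space of paths

Let $D=\Omega'\times\{+,-\}$, with equal weight on the two signs, and let $E=X\times D\times X$. An edge $\epsilon=(x,y,\pm,x')\in E$ has origin $o(\epsilon)=x$, terminus $t(\epsilon)=x'$ and reverse $\bar\epsilon=(x',y,\mp,x)$.

Identify the edges of sign $+$ with $Y$. Extend the action and the functions $v_g$ to $E$ by
$$g\bar\epsilon=\overline{g\epsilon},\qquad v_g(\bar\epsilon)=\overline{v_g(\epsilon)}.$$
By (10), on all of $E$ we have
$$v_g\,\sigma_g(v_h)=(u(g,h)\circ o)\;\overline{(u(g,h)\circ t)}\;v_{gh}.\tag{13}$$

Let $E_n=X\times(D\times X)^n$ be the space of paths of length $n$, with the product measure. The group $G$ acts on it edge by edge and preserves the measure. Put
$$\mathcal F=\bigoplus_{n\ge0}L^2(E_n),$$
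and let $\mathbf 1$ be the constant function in $L^2(E_0)=L^2(X)$.

For $a\in A$, let $\lambda(a)$ and $\rho(a)$ be multiplication by the value of $a$ at the first and last vertex of a path. For $\xi\in L^\infty(E)$, define creation operators of norm at most $\|\xi\|_\infty$ by
$$(\ell(\xi)F)(\epsilon\gamma)=\xi(\epsilon)F(\gamma),\qquad(r(\xi)F)(\gamma\epsilon)=F(\gamma)\xi(\epsilon).$$
Here $\gamma$ is a path, possibly of length zero, and juxtaposition is concatenation. Put $\xi^\sharp(\epsilon)=\overline{\xi(\bar\epsilon)}$ and
$$s(\xi)=\ell(\xi)+\ell(\xi^\sharp)^*,\qquad s'(\xi)=r(\xi)+r(\xi^\sharp)^*.$$
Let $N$ be the von Neumann algebra generated by $\lambda(A)$ and all the $s(\xi)$.

**Lemma 1.** *The algebra $N$ is isomorphic to $L\mathbb F_\infty$, and $\mathbf 1$ is a cyclic trace vector. The operators $\rho(a)$ and $s'(\xi)$ are right multiplication by $\lambda(a)$ and $s(\xi)$.*

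*Proof.* The space $\Omega'$ is nonatomic, so it has a Walsh basis $(\phi_j)$. Enumerate the functions
$$(y,\pm)\mapsto\phi_j(y),\qquad(y,\pm)\mapsto\pm\sqrt{-1}\,\phi_j(y)$$
as $\eta_1,\eta_2,\dots$. They form an orthonormal basis of $H=L^2(D)$, and their span is weak* dense in $L^\infty(D)$. As functions on $E$, they satisfy $\eta_i^\sharp=\eta_i$. Put $s_i=s(\eta_i)$.

Directly from the definitions,
$$s(a\otimes\eta_i\otimes a')=\lambda(a)s_i\lambda(a'),\qquad s'(a\otimes\eta_i\otimes a')=\rho(a')s'(\eta_i)\rho(a).$$
The maps $s$ and $s'$ are linear and continuous from the weak* topology to the weak operator topology. Hence $N$ is generated by $\lambda(A)$ and the $s_i$.

In $L^2(E_n)=L^2(X)\otimes(H\otimes L^2(X))^{\otimes n}$, split each copy of $L^2(X)$ as $\mathbb C1\oplus L^2_0(X)$ and delete the factors $\mathbb C1$. This identifies $\mathcal F$ with the direct sum of $\mathbb C\mathbf 1$ and all alternating tensor products of $L^2_0(X)$ and $\bigoplus_{k\ge1}H^{\otimes k}$. That space is the Hilbert space free product of $L^2(X)$ and the full Fock space of $H$.

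Under this identification, $\lambda(a)$ and $\ell(\eta_i)$ become the standard left actions on the free product. Likewise $\rho(a)$ and $r(\eta_i)$ become the standard right actions. By Voiculescu's theorem [VDN, §2.6], the field operators of the $\eta_i$ generate $L\mathbb F_\infty$ on the full Fock space, with the vacuum as cyclic trace vector. Since $A$ is diffuse,
$$N\cong A*L\mathbb F_\infty\cong L\mathbb Z*L\mathbb F_\infty\cong L\mathbb F_\infty,$$
acting in its tracial representation.

The assertion about right multiplication holds for $\rho(a)$ and $s'(\eta_i)$ by this identification. It extends to all $\xi$ by linearity and continuity. ∎

### 6.2. The kernel

Define unitaries $V_g$ on $\mathcal F$ by $V_g=\sigma_g$ on $L^2(X)$ and
$$(V_gF)(\epsilon_1\cdots\epsilon_n)=v_g(\epsilon_1)\cdots v_g(\epsilon_n)\,F(g^{-1}\epsilon_1\cdots g^{-1}\epsilon_n).$$
Then
$$V_g\lambda(a)V_g^*=\lambda(\sigma_ga),\quad V_g\ell(\xi)V_g^*=\ell(v_g\sigma_g\xi),\quad V_gr(\xi)V_g^*=r(v_g\sigma_g\xi).$$
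The map $\xi\mapsto v_g\sigma_g\xi$ is a bijection of $L^\infty(E)$ that commutes with $\sharp$. So $\alpha_g=\operatorname{Ad}V_g$ restricts to an automorphism of $N$. It is Borel in $g$ by (F2).

Multiply (13) over the edges of a path. The contributions of the interior vertices cancel, leaving
$$V_gV_h=\lambda(u(g,h))\,\rho\big(\overline{u(g,h)}\big)\,V_{gh}.$$
Since $\rho(A)$ commutes with $N$, equation (1) holds with the unitaries $\lambda(u(g,h))$. Equation (2) is again (9).

We obtain a Borel homomorphism $\kappa:G\to\operatorname{Out}(N)$ with obstruction $[\omega]$. As $L\mathbb F_\infty$ is full, $\operatorname{Out}(N)$ is a Polish group. Hence $\kappa$ is automatically continuous.

### 6.3. The kernel is a closed embedding

Identify $A$ with $\lambda(A)$, and let $\mathbb E_A:N\to A$ be the trace-preserving conditional expectation. We need a spectral gap estimate that is uniform in $g$.

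**Lemma 2.** *For every $g\in G$, every unitary $w\in N$ and every $k\ge1$,*
$$\|w-\mathbb E_Aw\|_2^2\le\frac4{\sqrt k}+\frac1{2k}\sum_{i=1}^k\|s_iw-w\alpha_g(s_i)\|_2^2.$$

*Proof.* Put $\ell_i=\ell(\eta_i)$ and $r_i=V_gr(\eta_i)V_g^*$. Each of these families consists of isometries with mutually orthogonal ranges. Let $\zeta=w\mathbf 1$ and
$$\Theta=\sum_{i=1}^k(\ell_i+\ell_i^*)(r_i+r_i^*).$$
By Lemma 1, $r_i+r_i^*$ is right multiplication by $\alpha_g(s_i)$. Since $\|s_i\|_2=1$,
$$\sum_{i=1}^k\|s_iw-w\alpha_g(s_i)\|_2^2=2k-2\operatorname{Re}\langle\Theta\zeta,\zeta\rangle.\tag{14}$$

If $J_1,\dots,J_k$ are isometries with orthogonal ranges and the $C_i$ are contractions, then $\|\sum J_iC_i\|\le\sqrt k$. Therefore each of $\sum\ell_ir_i$, $\sum\ell_ir_i^*$ and $\sum\ell_i^*r_i^*=(\sum r_i\ell_i)^*$ has norm at most $\sqrt k$.

The remaining term $\sum\ell_i^*r_i$ preserves path length. In positive length it equals $\sum r_i\ell_i^*$, so it has norm at most $\sqrt k$ there. In length zero its norm is at most $k$. The length-zero component of $\zeta$ is $(\mathbb E_Aw)\mathbf 1$. Hence
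$$\operatorname{Re}\langle\Theta\zeta,\zeta\rangle\le4\sqrt k+k\|\mathbb E_Aw\|_2^2.$$
Combine this with (14) and $\|w-\mathbb E_Aw\|_2^2=1-\|\mathbb E_Aw\|_2^2$. ∎

Suppose $\kappa(g_j)\to1$. Choose unitaries $w_j$ with $\operatorname{Ad}w_j\circ\alpha_{g_j}\to\mathrm{id}$. In Lemma 2, let $j\to\infty$ and then $k\to\infty$. This gives $\|w_j-\mathbb E_Aw_j\|_2\to0$.

Since $A$ is abelian, every $a\in A$ satisfies
$$\|w_j\sigma_{g_j}(a)w_j^*-\sigma_{g_j}(a)\|_2\le2\|a\|\,\|w_j-\mathbb E_Aw_j\|_2\longrightarrow0.$$
So $\sigma_{g_j}a\to a$ in $L^2$. It follows that $\sigma_{g_j}\to1$ strongly on $L^2(X)$, which contains $L^2(\mathcal P)$.

Let $O$ be any relatively compact open neighbourhood of $e$, and put $f(\Pi)=\#(\Pi\cap(O\times[0,1]))$. The variance formula for Poisson variables gives
$$\|\sigma_gf-f\|_2^2=\operatorname{Haar}(gO\,\triangle\,O).$$
Thus $g_jO$ meets $O$ for large $j$, that is, $g_j\in OO^{-1}$. As $O$ was arbitrary, $g_j\to e$.

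Applied to constant sequences, this shows that $\kappa$ is injective. In general it shows that $\kappa^{-1}$ is continuous. The image is therefore a locally compact subgroup of a Hausdorff group, and so it is closed. ∎

## 7. Examples and a remark

**The determinant classes.** On $\mathbb R^3$, let $\omega_t(a,b,c)=e^{it\det(a,b,c)}$. The antisymmetrization argument of [NS] shows that these classes are pairwise distinct. The alternating product over the six permutations of $(a,b,c)$ equals $1$ for a coboundary, and equals $e^{6it\det(a,b,c)}$ for $\omega_t$.

In [NS], determinant classes prevent a Weyl-twisted product from being made associative by scalar phases. Theorem C shows that the same equation can be solved by stationary random phases. Theorem A then gives, for each $t\ne0$, an $\mathbb R^3$-kernel on $R$ whose obstruction is nonzero but vanishes on every plane through the origin.

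**Hyperbolic volume.** Let $G=PSL_2(\mathbb C)$ and fix a point $o\in\mathbb H^3$. The signed volume of geodesic simplices defines cocycles
$$\omega_t(g,h,k)=\exp\big(it\operatorname{vol}(o,go,gho,ghko)\big).$$
Evaluating on the fundamental class of a closed oriented hyperbolic 3-manifold shows that $[\omega_t]\ne0$ for all but countably many $t$. This group has no nontrivial continuous homomorphism to a compact or discrete group, so these classes are not pulled back from the previously known cases. Theorems A and B realize them on $R$ and on $L\mathbb F_\infty$.

**Compactness of the coefficients.** Theorem C fails with $\mathbb R$ in place of $\mathbb T$. For $G=\mathbb Z$, Poincaré recurrence shows that the real 1-cocycle $k\mapsto k$ is not a coboundary on any probability-preserving system.
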